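\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{subsection}

\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cT{{\mathcal T}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fc{{\mathfrak c}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fl{{\mathfrak l}}
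\newcommand\fm{{\mathfrak m}}
\newcommand\ft{{\mathfrak t}}
\newcommand\tX{\widetilde X}
\newcommand\tY{\widetilde Y}
\newcommand\tD{\widetilde D}
\newcommand\hX{\widehat X}
\newcommand\aff{\operatorname{aff}}
\newcommand\ant{\operatorname{ant}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Spec{\operatorname{Spec}}

\title{Log canonical frames and spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A frame on a normal variety of dimension $n$ is a family of $n$
generically independent vector fields; we call it log canonical if its
degeneracy divisor is log canonical. We show that a complete normal
variety has such a frame if and only if it is a homogeneous bundle
over an abelian variety with spherical fibers. For varieties that are
only proper over some base, the same description holds \'etale locally
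on the base. This removes smoothness, normal crossings and
completeness from Brion's structure theorem for log homogeneous
varieties, and replaces its hypothesis by a necessary and sufficient
one. In particular, a normal singularity is spherical if and only if
it has a log canonical frame.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

A variety with sufficiently many vector fields tends to be built from
an abelian variety and a reductive group. The prototype is the theorem
of Borel and Remmert on complete homogeneous varieties. Its
logarithmic version is due to Brion \cite[Thm.~3.2.1]{Br07}: if $X$ is
complete and nonsingular, $D$ is a normal crossings divisor, and
$\cT_X(-\log D)$ is globally generated, then the Albanese morphism of
$X$ is a homogeneous fibration with spherical fibers. We shall call
the total space of such a fibration a \emph{spherical bundle}.

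\medskip

The hypothesis of that theorem is far from necessary, since spherical
varieties are often singular. Those that are log homogeneous were
characterized by Bien and Brion \cite{BB96} for reductive groups, and
recently by Pezzini \cite{Pe26} for all connected affine groups; these
characterizations concern complete nonsingular varieties. Beyond that
setting, the results we know of lead to toric geometry. Bergner
\cite{Be17} showed that a log canonical pair with locally free
logarithmic tangent sheaf is toroidal, and extended to log canonical
projective pairs Winkelmann's description \cite{Wi04} of the case
where this sheaf is trivial; see also \cite{DLB22}.

\medskip

Here we determine exactly when the conclusion of Brion's theorem
holds. Let $X$ be normal of dimension $n$. Any $n$ generically
independent vector fields degenerate along an anticanonical divisor
$\Delta$, and we say that they form a \emph{log canonical frame} if
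the pair $(X,\Delta)$ is log canonical. Log homogeneous varieties have
such frames (Lemma \ref{lem:bertini}). We show that \emph{a complete
normal variety is a spherical bundle if and only if it has a log
canonical frame}. It even suffices to check log canonicity at a single
point of a closed orbit (Thm.~\ref{thm:orbit}).

\medskip

Our main result dispenses with completeness as well. Let $f:X\to S$ be
proper, with $X$ normal and $f_*\cO_X=\cO_S$, and let $s\in S$. Then
\emph{$X$ has a log canonical frame near $f^{-1}(s)$ if and only if,
over an \'etale neighborhood of $s$, the morphism $f$ is isomorphic to
a contraction of a spherical bundle} (Thm.~\ref{thm:main}). No group
action is assumed. As far as we know, this is new already for a
nonsingular variety whose logarithmic tangent bundle is generated
relatively to $f$. Taking for $f$ the identity, we find that \emph{a
normal singularity occurs on a spherical variety if and only if it has
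a log canonical frame} (Cor.~\ref{cor:sing}). These statements may be
compared with the characterizations of toric varieties and
singularities by log canonical anticanonical divisors with many
components \cite{BMSZ18,MS21}.

\medskip

In the complete case, a suitable resolution brings us close to the
situation of \cite{Br07}, whose analysis of closed orbits we borrow;
the converse rests on the log homogeneity of nonsingular toroidal
varieties, as in \cite{BB96}. Most of the work lies in the relative
case, where the vector fields form a Lie algebra of infinite
dimension. We first construct a reductive group acting on the formal
neighborhood of the fiber, in the spirit of the work of Hauser and
M\"uller on singularities \cite{HM89}. Formal actions need not be
algebraizable, as the Tate curve shows. Here the obstruction lies in
the first cohomology of the dual complex of the fiber, and we prove
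that this group vanishes. We then algebraize, by an elementary case of
the coherent completeness theorem of Alper, Hall and Rydh
\cite{AHR20}, and conclude by Artin approximation.

\medskip

Section 1 relates frames to log homogeneous resolutions. Section 2
constructs the formal action and algebraizes it. The structure
theorems are proved in Section 3. That section ends with examples,
showing in particular that generation cannot be weakened to nefness,
and that the main theorem fails in every positive characteristic.

\bigskip

\noindent
{\bf Notation and conventions.}
We work over $\bC$, to allow a few analytic arguments; the structure
theorems carry over to algebraically closed fields of characteristic
zero by the Lefschetz principle. Varieties are irreducible, and points
are closed unless stated otherwise. A \emph{contraction} is a proper
morphism $f:X\to S$ of normal varieties such that $f_*\cO_X=\cO_S$.
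For a closed subset $D\subsetneq X$ with its reduced structure,
$\cT_X(-\log D)$ is the sheaf of derivations preserving the ideal of
$D$; its sections are called \emph{tangent to} $D$. For singularities
of pairs we follow \cite{KM98}.

Lie algebras are denoted by gothic letters. A connected algebraic
group $G$ has a largest connected affine subgroup $G_{\aff}$, and a
largest subgroup $G_{\ant}$ without nonconstant regular functions. The
latter is connected and central, $G/G_{\ant}$ is affine, and
$G=G_{\aff}G_{\ant}$; see \cite{BSU13}.

A normal variety under a connected reductive group $L$ is
\emph{spherical} if a Borel subgroup $B$ has an open orbit. It then
has rational singularities and finitely many $L$-orbits, whose
closures are spherical. It is \emph{toroidal} if every $B$-stable
prime divisor containing an $L$-orbit is $L$-stable. A nonsingular
toroidal variety is log homogeneous under $L$, by the local structure
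theorem. For these facts, see \cite[Secs.~15, 25, 29]{Ti11}.

\section{Log canonical frames}

\subsection{Definitions and basic properties}

Let $X$ be a normal variety of dimension $n$. A \emph{frame} on $X$ is
a family $\xi=(\xi_1,\dots,\xi_n)$ of global vector fields, linearly
independent over $\bC(X)$. Let $\Delta_\xi$ be the zero divisor of
$\xi_1\wedge\dots\wedge\xi_n$, so that $K_X+\Delta_\xi\sim0$. We say
that $\xi$ is \emph{log canonical} (at a point $x$) if the pair
$(X,\Delta_\xi)$ is log canonical (near $x$).

Let $\omega_\xi$ be the rational $n$-form with value $1$ on $\xi$. The
discrepancy of a prime divisor $E$ over $X$ is the order of
$\omega_\xi$ along $E$. Thus $\xi$ is log canonical if and only if
$\omega_\xi$ has at most a simple pole along every such $E$. In
particular, if $\tX\to X$ is a birational contraction, a frame on
$\tX$ is log canonical if and only if the induced frame on $X$ is.

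\begin{lemma}\label{lem:bertini}
Let $X$ be nonsingular and $D$ a divisor with normal crossings. Any
space $V$ of global sections generating $\cT_X(-\log D)$ contains a
log canonical frame.
\end{lemma}

\begin{proof}
We may assume that $V$ has finite dimension. Let
$M\subset X\times V^n$ be the zero divisor of the tautological section
of $\wedge^n\cT_X(-\log D)$. Locally on $X$, the evaluation map splits,
so that $X\times V^n$ is the product of $X$, the space of $n\times n$
matrices and an affine space, and $M$ is given by the determinant.

The determinantal hypersurface is log canonical: it is resolved by
blowing up the loci of corank $\ge i$ for $i=n,\dots,2$, and the
exceptional divisors have log discrepancies $i^2-i$. Hence
$(X\times V^n,\,D\times V^n+M)$ is log canonical. By generic
smoothness on a log resolution, so is its fiber at a general
$\xi\in V^n$. This fiber is $(X,\Delta_\xi)$.
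\end{proof}

\subsection{Nonsingular models}

Conversely, log canonical frames yield log homogeneous resolutions.

\begin{proposition}\label{prop:model}
Let $X$ be normal and let $\fg\subseteq\Gamma(X,\cT_X)$ be a Lie
subalgebra, of any dimension, containing a frame. There are a
birational contraction $\pi:\tX\to X$ with $\tX$ nonsingular, a simple
normal crossings divisor $\tD$, and an effective divisor $N$ supported
in $\tD$, with the following properties.

\smallskip\noindent
{\rm (i)} $\fg$ lifts to vector fields tangent to $\tD$, which generate
$\cT_{\tX}(-\log\tD)$ exactly outside $N$. If $\fg$ comes from an
action of a connected algebraic group, that action lifts and preserves
$\tD$.

\smallskip\noindent
{\rm (ii)} If $U\to X$ is \'etale and $U$ has a log canonical frame
consisting of sections of $\cO_U\,\fg\subseteq\cT_U$, then $\pi(N)$
does not meet the image of $U$.

\smallskip\noindent
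{\rm (iii)} $\fg$ contains a log canonical frame if and only if $N=0$.

\smallskip
We may also arrange that finitely many given nonzero $\fg$-stable
ideal sheaves pull back to ideals of divisors supported in $\tD$.
\end{proposition}

\begin{proof}
We use resolution and principalization algorithms that are functorial
for smooth morphisms and local analytic isomorphisms
\cite{BM97}, \cite[Ch.~3]{Ko07}. Group actions and local flows lift to
them, provided they preserve the ideal in question. Hence so do vector
fields; compare \cite[Sec.~4]{GKK10}.

Lift $\fg$ to the resolution $X_1\to X$. Then $\wedge^n\fg$ generates
a subsheaf $\cJ\omega_{X_1}^{-1}$ of $\omega_{X_1}^{-1}$, stable under
Lie derivation by $\fg$. So the nonzero ideal $\cJ$ is $\fg$-stable.
Let $\sigma:\tX\to X_1$ be the principalization of the product of
$\cJ$ with the pull-backs of the given ideals, and let $\tD$ be the
support of the resulting divisor. Each factor becomes invertible, and
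$\sigma$ is an isomorphism outside $\tD$. The lifted fields preserve
that divisor, and hence are tangent to $\tD$.

The subsheaf of $\omega_{\tX}^{-1}$ generated by $\wedge^n\fg$ is
mapped isomorphically onto
$\cJ\cO_{\tX}\cdot\sigma^*\omega_{X_1}^{-1}$, so it is invertible. It
therefore equals $\wedge^n\cT_{\tX}(-\log\tD)\otimes\cO(-N)$ for an
effective divisor $N$ supported in $\tD$. This proves (i). For any
frame $\xi$ in $\cO_U\,\fg$, the form $\omega_\xi$ has a pole of order
at least $2$ along each component of $N\times_XU$. This gives (ii),
and (iii) follows with Lemma \ref{lem:bertini}.
\end{proof}

If $f:X\to S$ is a contraction, every vector field on $X$ induces one
on $S$. We can require these to vanish at a given point.

\begin{lemma}\label{lem:vanish}
Let $f:X\to S$ be a contraction, $s\in S$, and assume that $X$ has a
log canonical frame tangent to a closed subset $D$. After shrinking
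$S$ around $s$, there is such a frame whose members preserve the
maximal ideal $\fm_s$.
\end{lemma}

\begin{proof}
Take $S$ affine and let $\fg=\Gamma(X,\cT_X(-\log D))$, a module over
$\cO(S)$. Let $m$ be the dimension of its image in $T_sS$. After
shrinking $S$, there are $t_1,\dots,t_m\in\fm_s$ and
$\eta_1,\dots,\eta_m\in\fg$ with $\eta_i(t_j)=\delta_{ij}$. Then
$\fg=\fh\oplus\bigoplus_i\cO(S)\eta_i$, where $\fh$ consists of the
fields killing all $t_j$. By the choice of $m$, these fields preserve
$\fm_s$.

Let $(\tX,\tD)$ be as in Proposition \ref{prop:model}, so that $N=0$.
The $\eta_i$ are tangent to all strata of $\tD$, and hence the map
$(t_1,\dots,t_m)$ is smooth on each stratum. So
$D^+=\tD+\operatorname{div}(t_1\cdots t_m)$ has normal crossings, and
$\cT_{\tX}(-\log D^+)$ is generated by $\fh$ and the $t_i\eta_i$.
Lemma \ref{lem:bertini} applies.
\end{proof}

\subsection{Complete strata}

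We need a version of \cite[Lems.~3.1.1, 3.1.2]{Br07} for a group that
acts only on an infinitesimal neighborhood.

Let $X$ be nonsingular, $D=\sum D_i$ a simple normal crossings divisor
and $Z$ a complete stratum. Let $W\subseteq X$ be a connected closed
subscheme whose ideal is contained in $\cI_Z^2$. Suppose that a
connected algebraic group $G$ acts faithfully on $W$ and preserves
each subscheme $D_i\cap W$.

At $z\in Z$, choose local coordinates $t_1,\dots,t_n$ such that $D$
has equation $t_1\cdots t_r=0$. Any $\xi\in\fg$ determines scalars
$a_i$, by $\xi(t_i)\equiv a_it_i \bmod\fm_z^2$ for $i\le r$ and
$a_i=\xi(t_i)(z)$ for $i>r$. So $\xi$ has a \emph{value}
$$
\sum_{i\le r}a_it_i\partial_i+\sum_{i>r}a_i\partial_i
\;\in\; T_zX(-\log D),
$$
which is the usual one if $\xi$ is induced by a logarithmic vector
field, algebraic or formal.

\begin{lemma}\label{lem:stratum}
Assume that $\fg\to T_zX(-\log D)$ is surjective for all $z\in Z$. Let
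$L$ be a Levi subgroup of $G_{\aff}$ and $B$ a Borel subgroup of $L$.
Then $LG_{\ant}$ is transitive on $Z$, and
$\fb+\fg_{\ant}\to T_zX(-\log D)$ is surjective for some $z\in Z$.
\end{lemma}

\begin{proof}
The group $G$ preserves $Z$ and has open orbits there, so it is
transitive. We check that $G_z$ is affine. The group $(G_z^0)_{\ant}$
has no nontrivial linear representation, so it acts trivially on all
infinitesimal neighborhoods of its fixed points. Its fixed subscheme
is thus open and closed in $W$. Hence it equals $W$, and the group is
trivial. In particular, $G_z^0\subseteq G_{\aff}$.

The orbits of the normal subgroup $G_{\aff}$ in $Z$ are closed, hence
complete. So $G_z^0$ is a parabolic subgroup of $G_{\aff}$, and
contains its unipotent radical. This gives the first assertion. We may
choose $z$ so that $G_z$ contains a maximal torus $T$ of $B$ and the
opposite Borel subgroup of $L$. Then $\fb+\fg_{\ant}$ maps onto
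$T_zZ$. The kernel $\bC^r$ of $T_zX(-\log D)\to T_zZ$ is the image of
$\fg_z$, and the map $\fg_z\to\bC^r$ is given by the differentials of
the characters by which $G_z^0$ acts on the normal lines. As $T$ is a
maximal torus of $G_z^0$, the subalgebra $\ft\subseteq\fb$ already
maps onto $\bC^r$.
\end{proof}

\section{Formal actions}

Throughout this section, $f:X\to S$ is a contraction with $\dim S>0$,
$s$ is a point of $S$, and $X$ has a log canonical frame tangent to a
closed subset $D$.

We take $S$ affine and small enough for Lemma \ref{lem:vanish}. We
then apply Proposition \ref{prop:model} to the Lie algebra $\fg$ of
fields that are tangent to $D$ and preserve $\fm_s$, and to the ideals
$\cI_D$ and $\fm_s\cO_X$. This yields $\pi:\tX\to X$ and
$\tD=\sum\tD_i$ such that $\fg$ generates $\cT_{\tX}(-\log\tD)$. Both
$\pi^{-1}(D)$ and the reduced fiber $F$ of $f\pi$ at $s$ are unions of
components of $\tD$, and $F$ is complete and connected.

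Put $\cI=\cO_{\tX}(-F)$. Let $F_j$ be the subscheme defined by
$\cI^{j+1}$, and $\hX$ the formal completion of $\tX$ along $F$. Let
$R=\widehat{\cO}_{S,s}$, with maximal ideal $\fm$. A subscript $R$
denotes base change to $\Spec R$. The scheme $\tX_R$ is regular and
$\cO(\tX_R)=R$; hence it is integral.

\subsection{The reductive group}
\label{subsec:group}

Let $H_j$ be the neutral component of the group of automorphisms of
$F_j$ that preserve every $\tD_i\cap F_j$. It is an algebraic group
\cite{MO67}. The images of the $H_{j'}$ in $H_j$ stabilize for large
$j'$; denote the stable image by $G_j$. Then $G_{j+1}\to G_j$ is
surjective, and $\fg_j$ contains the image of $\fg$.

For $j\ge1$, the kernel of $G_{j+1}\to G_j$ embeds by $g\mapsto g-1$
into the vector group of derivations from $\cO_{F_1}$ to
$\cI^{j+1}/\cI^{j+2}$. So a Levi subgroup $L$ of $(G_1)_{\aff}$ lifts
successively to all $G_j$. We fix such lifts, and a Borel subgroup $B$
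of $L$. Thus $L$ acts on $\hX$, algebraically on each $F_j$.

The maps $(G_{j+1})_{\ant}\to(G_j)_{\ant}$ are also surjective. Put
$$
\fc=\varprojlim\,(\fg_j)_{\ant}.
$$
This is a commutative Lie algebra of $L$-invariant vector fields on
$\hX$, tangent to all $\tD_i$. It kills $R=\varprojlim\cO(F_j)$, because
$(G_j)_{\ant}$ acts trivially on the finite-dimensional space
$\cO(F_j)$.

Fix a stratum $Z\subseteq F$ of minimal dimension; it is complete.
Lemma \ref{lem:stratum}, applied to $G_1$ acting on $F_1$, yields:

\begin{lemma}\label{lem:gen}
The fields of $\fl+\fc$ generate $\cT_Z$, and
$\fb+\fc\to T_z\tX(-\log\tD)$ is surjective for some $z\in Z$.
\end{lemma}

By Grothendieck's existence theorem \cite[III.5]{EGA}, the abstract
group $L$ acts on the scheme $\tX_R$, compatibly with its action on
$R$. This action descends to $X_R$. Indeed, for $x\in f^{-1}(s)$, the
rigidity lemma applied to
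$$
L\times\pi^{-1}(x)\to X,\qquad (g,y)\mapsto\pi(gy)
$$
shows that each $\pi g$ contracts $\pi^{-1}(x)$. So $\pi g$ factors
through $\pi$ over a neighborhood of $x$ in $X_R$, and these
neighborhoods cover $X_R$.

By a \emph{linearized} line bundle $\cN$ on $\tX_R$, we mean one with
compatible $L$-linearizations on all $F_j$. We shall use the following
fact:

\smallskip\noindent
$(*)$ \emph{Every $L$-stable $R$-submodule $M$ of $\Gamma(\tX_R,\cN)$
is generated by a finite-dimensional rational $L$-submodule.}

\smallskip\noindent
Indeed, the $M/\fm^iM$ are rational $L$-modules, by the theorem on
formal functions and the Artin--Rees lemma. So $M/\fm M$ lifts
equivariantly to each of them in turn, hence to $M$, and Nakayama's
lemma applies.

\subsection{The base}

The next lemma is a special case of \cite[Thm.~1.3]{AHR20}, with a
short direct proof.

\begin{lemma}\label{lem:modules}
Let $S'=\Spec R'$ be an affine $L$-variety such that $(R')^L=\bC$,
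with a fixed point $s'$. Let $M$ be a finite $R'$-module with a
compatible rational $L$-action, and $\widehat M$ its completion at
$s'$. Then $\widehat M$ is the product of the isotypic components of
$M$. Every $L$-stable $\widehat{R'}$-submodule $K$ of $\widehat M$ is
generated by $K\cap M$.
\end{lemma}

\begin{proof}
Invariants separate disjoint closed stable subsets, so every nonempty
closed stable subset of $S'$ contains $s'$. Let $\fm'$ be the ideal of
$s'$. The support of $\bigcap_i(\fm')^iM$ is stable and misses $s'$,
so this intersection is zero. Each isotypic component $M_\lambda$ is
finite over $(R')^L=\bC$; it therefore meets $(\fm')^iM$ trivially for
large $i$. This gives $\widehat M=\prod_\lambda M_\lambda$.

The submodule $K$ is closed, and its image in each $M/(\fm')^iM$ is
$L$-stable. So $K$ contains the isotypic components of its elements,
and $K\cap M$ is dense in $K$. The submodule generated by $K\cap M$ is
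closed, hence equal to $K$.
\end{proof}

\begin{proposition}\label{prop:base}
There is an affine spherical $L$-variety $S'$ with a fixed point $s'$
such that $\widehat{\cO}_{S',s'}\cong R$, equivariantly.
\end{proposition}

\begin{proof}
By $(*)$, the ideal $\fm$ is generated by a finite-dimensional
rational submodule. Let $R'\subseteq R$ be the algebra that it
generates, $S'=\Spec R'$, and $s'$ the point defined by $R'\cap\fm$.

Take $z$ as in Lemma \ref{lem:gen}. Since $\tX_R$ is integral, $R$
embeds in $\widehat{\cO}_{\tX,z}=\bC[[t_1,\dots,t_n]]$. A $B$-invariant
element of $\bC(S')$ is killed by $\fb+\fc$. By Lemma \ref{lem:gen} it
is killed by all $\partial/\partial t_i$, so it is constant. Hence
$(R')^L=\bC$, and $B$ has an open orbit in $S'$ by Rosenlicht's
theorem.

The map $\widehat{R'}\to R$ is surjective. Its kernel is $L$-stable
and meets $R'$ trivially, so it is zero by Lemma \ref{lem:modules}.
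Since $R$ is normal, $S'$ is normal at $s'$. The nonnormal locus is
closed, stable and misses $s'$, hence is empty.
\end{proof}

\begin{corollary}\label{cor:rational}
The varieties $S$ and $X$ have rational singularities. In particular,
all fibers $\Phi$ of their resolutions satisfy $H^1(\Phi,\bZ)=0$.
\end{corollary}

\begin{proof}
Rationality of a singularity depends only on the completed local ring.
So we may apply the proposition to $f$, and to the identity of $X$, at
any point. For a resolution $\rho$ of a normal variety, the
exponential sequence embeds $R^1\rho_*\bZ$ into $R^1\rho_*\cO$.
\end{proof}

\subsection{Linearization}

Let $\Sigma$ be the dual complex of $F$. Its cells correspond to the
connected components of the intersections of components of $F$.

\begin{proposition}\label{prop:dual}
We have $H^1(\Sigma,\bZ)=0$.
\end{proposition}

\begin{proof}
This group is torsion-free, and $H^1(\Sigma,\bQ)$ is the weight zero
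part $W_0H^1(F,\bQ)$; see \cite{PS08}. Let $c\in W_0H^1(F,\bQ)$. It
extends to the preimage $\tX_U$ of a connected analytic neighborhood
$U$ of $s$.

Let $S_0$ be the dense open subset of the nonsingular locus of $S$
where $\fg$ generates $\cT_S$. The flows of $\fg$ make $\tX$ an
analytically locally trivial bundle over $S_0$, with connected fibers.
Since $S$ is normal, $U_0=U\cap S_0$ is connected.

We first show that $c$ vanishes on the fibers over $U_0$. Choose a
nonsingular pointed curve $(\Gamma,0)\to(S,s)$ that maps
$\Gamma\setminus\{0\}$ to $S_0$. Let $W$ be a resolution of the main
component of $\tX\times_S\Gamma$, projective over $\Gamma$, such that
the support of $W_0$ has normal crossings. For small $t\neq0$, the
fiber $W_t$ is nonsingular and birational to $\tX_t$, so they have the
same $H^1$. By local triviality, the Hodge filtration on $H^1(W_t)$ is
flat. The monodromy thus preserves a lattice and a positive definite
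hermitian form, and has finite order. So the limit mixed Hodge
structure $H^1_{\lim}$ is pure of weight $1$. The maps
$$
H^1(F,\bQ)\to H^1(W_0,\bQ)\to H^1_{\lim}
$$
are morphisms of mixed Hodge structures \cite[Ch.~11]{PS08}, so their
composition kills $c$. Hence $c$ vanishes on one fiber over $U_0$, and
therefore on all.

It follows that $c|_{\tX_{U_0}}$ is the pull-back of some
$b\in H^1(U_0,\bQ)$. Let $\rho:\widetilde S\to S$ be a resolution that
is an isomorphism over $S_0$. Consider a small disc in an algebraic
curve, transversal at a general point to a divisorial component of
$\rho^{-1}(U)\setminus U_0$. Since $f\pi$ is proper and surjective, a
finite cover of this disc, ramified at its center, lifts to $\tX_U$.
As $c$ vanishes on the boundary of the lifted disc, $b$ vanishes on
the boundary of the original one. So $b$ extends to $\rho^{-1}(U)$.

By Corollary \ref{cor:rational}, $b$ becomes zero after shrinking $U$.
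Finally, restriction from the manifold $\tX_U$ to the complement
$\tX_{U_0}$ of an analytic subset is injective on $H^1$. Thus $c=0$.
\end{proof}

A line bundle on $\tX$ need not be $L$-invariant on $\hX$, but it can
be corrected without changing its restriction to $F$.

\begin{lemma}\label{lem:lin}
For any line bundle $\cM$ on $\tX$, there are $e\ge1$ and a linearized
line bundle $\cN$ on $\tX_R$ such that $\cN|_F\cong\cM^e|_F$.
\end{lemma}

\begin{proof}
The components of $F$ are complete and nonsingular, so some power
$\cM^e$ has a linearization on each of them \cite[Cor.~1.6]{MFK94}. On
a connected component of a double intersection, the two linearizations
differ by a character of $L$. These characters form a $1$-cocycle on
$\Sigma$ with values in a lattice, which is a coboundary by
Proposition \ref{prop:dual}. After twisting by characters, the
linearizations therefore agree on intersections. As $F$ has simple
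normal crossings, they glue to a linearization of $\cM^e|_F$.

Put $\cI_j=\cI/\cI^{j+1}$. The exponential gives an exact sequence
$$
0\to\cI_j\to\cO_{F_j}^*\to\cO_F^*\to1,
$$
and likewise on the simplicial scheme $L^\bullet\times F_j$ of the
action. Since $L$ is reductive, the equivariant cohomology of $\cI_j$
is the invariant part of its cohomology. As $\cO(F)=\bC$, we obtain an
exact sequence
$$
0\to H^1(\cI_j)^L\to\Pic^L(F_j)\to\Pic^L(F)\to H^2(\cI_j)^L.
$$
It maps to the analogous sequence without $L$, injectively on the last
term. The bundle $\cM^e|_F$ extends to $F_j$, so it also extends as a
linearized bundle. The classes of such extensions form a
finite-dimensional affine space, and the restriction maps are affine.
By the Mittag-Leffler condition there is a compatible system of
extensions. The existence theorem yields $\cN$.
\end{proof}

\subsection{Algebraization}

Identify $R$ with $\widehat{\cO}_{S',s'}$ by Proposition
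\ref{prop:base}. An $L$-scheme $W'$ over $S'$ gives an $R$-scheme
$W'_R$ with a compatible action of the abstract group $L$.

The action map $L\times\Spec R\to S'$ is flat. It is surjective,
because every orbit closure contains $s'$. The pull-back of $W'$ under
this map is $L\times W'_R$. Hence properties satisfying faithfully
flat descent pass from $W'_R$ to $W'$, and similarly for equivariant
morphisms and sheaves.

We call an $L$-scheme over $S'$, or an $R$-scheme with a compatible
action of the abstract group $L$, \emph{locally linear} if it is
separated and is a finite union of stable open subschemes, each having
an equivariant immersion into $\bP(V)$ over the base. Here $V$ denotes
a finite-dimensional rational $L$-module.

\begin{lemma}\label{lem:equiv}
The functor $W'\mapsto W'_R$ is an equivalence between locally linear
schemes over $S'$ and over $R$.
\end{lemma}

\begin{proof}
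Apply Lemma \ref{lem:modules} in each degree to the homogeneous ideal
of a stable closed subscheme of $\bP(V)_R$. This shows that the
subscheme comes from a stable closed subscheme of $\bP(V)\times S'$,
which is unique by descent. Taking complements and closures, we get
the same for stable locally closed subschemes.

The graph of an equivariant morphism between two such subschemes is
again one, by the Segre embedding. So it comes from a subscheme over
$S'$, which is a graph by descent. Thus the functor is fully faithful
on such subschemes, and respects their stable open covers. The lemma
follows by gluing.
\end{proof}

\begin{proposition}\label{prop:linear}
The schemes $X_R$ and $\tX_R$ are locally linear.
\end{proposition}

\begin{proof}
We treat $X_R$; for $\tX_R$, replace $\pi$ by the identity.

We first claim that any line bundle $\cP$ on $\tX_R$ which is trivial
on $F$ descends to $X_R$. Let $x\in f^{-1}(s)$, and let $\Phi$ be the
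reduced fiber $\pi^{-1}(x)$, with ideal $\cK$. Since $\cO(\Phi)=\bC$
and $R^1\pi_*\cO_{\tX}=0$, we have $R^1\pi_*\cK=0$. By the
exponential, the restrictions of $\cP$ to the infinitesimal
neighborhoods of $\Phi$ define an element of
$$
\varprojlim H^1(\cK/\cK^{j+1})=(R^1\pi_*\cK)^\wedge_x=0.
$$
So these restrictions are trivial. By formal functions, $\cP$ is
trivial over a neighborhood of $x$ in $X_R$. Such neighborhoods cover
$X_R$, which proves the claim.

Let $U\subseteq X$ be a nonempty affine open subset. By Chow's lemma
\cite[I.5.7.14]{RG71}, there is a birational contraction
$\mu:\overline U\to X$ which is an isomorphism over $U$, with
$\overline U$ projective over $S$. Let $\cH$ be ample on
$\overline U$. The rational map $\tX\dashrightarrow\overline U$ is
defined on $\pi^{-1}(U)$ and in codimension one. So the pull-back of
$\cH$ extends to a line bundle $\cM$ on $\tX$.

Take $e$ and $\cN$ as in Lemma \ref{lem:lin}. By the claim,
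$\cN=\cM^e\otimes\pi^*\cP_0$ for a line bundle $\cP_0$ on $X_R$,
numerically trivial on $f^{-1}(s)$. Thus $\cH^e\otimes\mu^*\cP_0$ is
ample on the closed fiber of $\overline U_R$, and hence on
$\overline U_R$. Choose $m$ such that its $m$-th power is very ample.
The sections of this power extend to sections of $\cN^m$ on the
regular scheme $\tX_R$. Over $U_R$, the bundle $\cN^m$ is the
pull-back of that power.

By $(*)$, a rational submodule $V$ of finite dimension generates
$\Gamma(\tX_R,\cN^m)$. It defines an equivariant rational map
$X_R\dashrightarrow\bP(V)_R$ which is an immersion on $U_R$. Let
$\Omega$ be the union of the $L$-translates of $U_R$. The map from
$\Omega$ to the closure of its image is separated, birational and a
local isomorphism, hence an open immersion. Letting $U$ run over a
finite affine cover of $X$ completes the proof.
\end{proof}

We thus obtain equivariant morphisms
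\begin{equation}\label{eqn:model}
\tX'\overset{\pi'}{\longrightarrow}X'\overset{f'}{\longrightarrow}S'
\end{equation}
whose base change to $R$ is $\tX_R\to X_R\to\Spec R$. By descent, they
are contractions of normal varieties, $\tX'$ is nonsingular, and
$\pi'$ is birational. The $\tD_i$ give $L$-stable reduced subschemes
$\tD'_i$ of $\tX'$. Let $D'\subset X'$ be the image of those
$\tD'_i$ for which $\tD_i\subseteq\pi^{-1}(D)$. Then $D'_R=D_R$. The
completion of $\tX'$ along its fiber at $s'$ is $\hX$, with the given
action of $L$.

It remains to integrate $\fc$.

\begin{lemma}\label{lem:C}
There is a connected algebraic group $C$ acting on $\tX'$ and $X'$
over $S'$, commuting with $L$ and preserving $D'$ and $Z$, whose vector
fields include those of $\fc$.
\end{lemma}

\begin{proof}
The elements of $\fc$ are $R$-linear derivations, hence invariant
elements of the completion of $\Gamma(\tX',\cT_{\tX'/S'})$. By Lemma
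\ref{lem:modules} they are algebraic, invariant vector fields on
$\tX'$ over $S'$. They are tangent to $Z$ and, by descent, to the
$\tD'_i$.

Let $L/H$ be the open orbit of $S'$. Its preimage is
$\tX'_0=L\times^H\Phi$, where $\Phi$ is complete, and $\fc$ embeds in
$\Gamma(\Phi,\cT_\Phi)^H$. Let $C$ be the Zariski closure of the
subgroup $\exp(\fc)$ of $\Aut^0(\Phi)$. It commutes with $H$, so it
acts on $\tX'_0$ and commutes with $L$. The fields of $\fc$ are tangent
to the fibers of a proper map, so their flows are defined for all
times. Hence each element of $\exp(\fc)$ extends to a biholomorphic
automorphism of $\tX'$. Being birational, this automorphism is
algebraic.

Let $\Gamma\subseteq C\times\tX'\times_{S'}\tX'$ be the closure of the
graph of the action on $\tX'_0$. The projection
$p:\Gamma\to C\times\tX'$ is proper and birational. For $c$ in a dense
open subset $C_0$, the set $\Gamma_c$ is the closure of the graph of
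$c$. The set of those $c$ for which $\Gamma_c\to\tX'$ has an infinite
fiber is constructible, and misses the dense set $C_0\cap\exp(\fc)$.
So it is not dense. By Zariski's main theorem, $p$ is an isomorphism
over $C_1\times\tX'$ for some dense open $C_1\subseteq C$. The
translates of $C_1$ by $\exp(\fc)$ cover $C$, and therefore $C$ acts
on $\tX'$.

By density of $\exp(\fc)$, this action preserves $Z$ and the $\tD'_i$.
It descends to $X'$ by Blanchard's lemma \cite[Prop.~4.2.1]{BSU13}.
\end{proof}

\section{Spherical bundles}

\subsection{Varieties with a complete orbit}

Let $G$ be a connected algebraic group and $L$ a Levi subgroup of
$G_{\aff}$. A $G$-variety $X$ is a \emph{spherical bundle} if
$$
X\cong G\times^IY,
$$
where the closed subgroup $I$ contains $G_{\aff}$ with finite index,
and the $I$-variety $Y$ is spherical under $L$. As $Y$ is rational,
the projection to the abelian variety $G/I$ is then the Albanese
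morphism. We do not assume that $Y$ is complete or nonsingular.

\begin{lemma}\label{lem:converse}
A spherical bundle has a log canonical frame in $\fg$.
\end{lemma}

\begin{proof}
There is an open orbit, so $\fg$ contains a frame. Let $(\tX,\tD,N)$ be
as in Proposition \ref{prop:model}. Then $\tX=G\times^I\tY$ with $\tY$
nonsingular and spherical. The union of the $L$-orbits of codimension
at most $1$ in $\tY$ is toroidal, hence log homogeneous. So $\fl$
generates $\cT_{\tY}(-\log(\tD\cap\tY))$ at the general points of
$\tD\cap\tY$. Moreover, $\fg$ generates the normal bundle of $\tY$.
Hence these points do not lie in $N$. Every component of $\tD$ meets
$\tY$, so $N=0$.
\end{proof}

\begin{theorem}\label{thm:orbit}
Let a connected algebraic group $G$ act faithfully on a normal variety
$X$, with at least one complete orbit. The following are equivalent:

\smallskip\noindent
{\rm (i)} $\fg$ contains a log canonical frame.

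\smallskip\noindent
{\rm (ii)} $\fg$ contains a frame which is log canonical at some point
of a complete orbit.

\smallskip\noindent
{\rm (iii)} $X$ is a spherical bundle under $G$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:converse}, only (ii)$\Rightarrow$(iii) needs proof.
Let $x$ be the point in (ii), and $(\tX,\tD,N)$ as in Proposition
\ref{prop:model}. The $G$-stable divisor $N$ misses $\pi^{-1}(x)$, and
hence the complete set $\pi^{-1}(G\cdot x)$. A closed orbit in this
set is open in its stratum, so it is a complete stratum.

By \cite[Prop.~2.4.1]{Br07}, the nonsingular almost homogeneous variety
$\tX$ is of the form $G\times^I\tY$, where $I^0=G_{\aff}$ acts
faithfully on the nonsingular variety $\tY$. By the same result,
$\tY\setminus N$ is log homogeneous under $G_{\aff}$. It contains a
complete stratum, so Lemma \ref{lem:stratum} shows that a Borel
subgroup of $L$ has an open orbit in $\tY$. Thus $\tX$ is a spherical
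bundle.

By Lemma \ref{lem:converse}, $\tX$ has a log canonical frame, and hence
so has $X$. By Corollary \ref{cor:rational}, every fiber $\Phi$ of
$\pi$ satisfies $H^1(\Phi,\bZ)=0$. So the map $\Phi\to G/I$ lifts to
the universal cover, and is constant. Therefore $\tX\to G/I$ factors
through $X$, and $X=G\times^IY$ with $Y=\pi(\tY)$. This variety is
normal and equivariantly birational to $\tY$, hence spherical.
\end{proof}

\begin{corollary}
A complete normal variety $X$ is spherical under some reductive group
if and only if it has a log canonical frame and $H^1(X,\cO_X)=0$.
\end{corollary}

\begin{proof}
A complete spherical variety is rational with rational singularities,
so both conditions are necessary. Conversely, apply the theorem to
$G=\Aut^0(X)$, whose Lie algebra is $\Gamma(X,\cT_X)$. As
$H^1(G/I,\cO)$ injects into $H^1(X,\cO_X)$, the variety $G/I$ is a
point.
\end{proof}

\subsection{Structure}

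We can now describe arbitrary contractions.

\begin{theorem}\label{thm:main}
Let $f:X\to S$ be a contraction, $D\subsetneq X$ a closed subset,
possibly empty, and $s\in S$. The following are equivalent:

\smallskip\noindent
{\rm (i)} The preimage of some open neighborhood of $s$ has a log
canonical frame tangent to $D$.

\smallskip\noindent
{\rm (ii)} There are a spherical bundle $X'$ under a connected
algebraic group $G$, a $G$-stable closed subset $D'$, a contraction
$f':X'\to S'$, and \'etale morphisms
$$
(S,s)\longleftarrow(U,u)\longrightarrow(S',s')
$$
such that $(X,D)\times_SU\cong(X',D')\times_{S'}U$ over $U$.

\smallskip
In {\rm (ii)}, we may take $f'$ equivariant, $S'$ affine and
spherical, and $s'$ fixed.

Condition {\rm (i)} holds at every $s$ if $X$ is nonsingular, $D$ is a
divisor with normal crossings, and the map
$f^*f_*\cT_X(-\log D)\to\cT_X(-\log D)$ is surjective.
\end{theorem}

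\begin{proof}
(i)$\Rightarrow$(ii) If $S$ is a point, apply Theorem \ref{thm:orbit}
to $\Aut^0(X,D)$. Otherwise we are in the setting of Section 2.
Consider the varieties (\ref{eqn:model}) and the group $C$ of Lemma
\ref{lem:C}. Let $G$ be the quotient of $L\times C$ that acts
faithfully on $X'$.

By Lemma \ref{lem:gen}, $Z$ is a complete $G$-orbit in $\tX'$.
Moreover, $\fl+\fc$ contains $n$ fields that form a basis of the
logarithmic vector fields on the formal neighborhood of some $z\in Z$.
Their degeneracy divisor on $\tX'$ has normal crossings at $z$. By
Theorem \ref{thm:orbit}, the Lie algebra of $G$ contains a log
canonical frame on $\tX'$, and hence on $X'$. The orbit $\pi'(Z)$ is
complete, so the same theorem shows that $X'$ is a spherical bundle.

To an $\cO_{S,s}$-algebra $A$, attach the set of pairs consisting of a
morphism $\Spec A\to S'$ and an isomorphism between the pull-backs of
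$(X,D)$ and $(X',D')$ to $A$. This functor commutes with filtered
colimits \cite[IV.8]{EGA}, and we have constructed an element over
$R$. By Artin approximation \cite[Thm.~1.12]{Ar69}, there is an element
over an \'etale neighborhood $(U,u)$ of $(S,s)$ which agrees with it
modulo $\fm^2$. The induced map
$\widehat{\cO}_{S',s'}\to\widehat{\cO}_{U,u}$ is then surjective. Both
rings are isomorphic to the noetherian ring $R$, so this map is
bijective. Thus $U\to S'$ is \'etale after shrinking $U$.

(ii)$\Rightarrow$(i) We may take $S$ and $U$ affine. By Lemma
\ref{lem:converse}, $X\times_SU$ has a log canonical frame tangent to
$D\times_SU$. By flat base change, its members lie in
$\fg\otimes_{\cO(S)}\cO(U)$, where $\fg=\Gamma(X,\cT_X(-\log D))$. In
particular, $\fg$ contains a frame. By Proposition
\ref{prop:model}(ii), the closed set $f\pi(N)$ does not contain $s$.
Lemma \ref{lem:bertini} gives the desired frame over its complement.

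The last assertion also follows from Lemma \ref{lem:bertini}.
\end{proof}

Call a pair $(X,D)$ \emph{locally spherical} at $x$ if it is
isomorphic, \'etale locally at $x$, to a spherical variety with a
stable closed subset. When $f$ is the identity, so is $f'$, and we
obtain:

\begin{corollary}\label{cor:sing}
Let $X$ be normal. The pair $(X,D)$ is locally spherical at $x$ if and
only if some neighborhood of $x$ has a log canonical frame tangent to
$D$.
\end{corollary}

The theorem also controls the special fibers of $f$.

\begin{corollary}
If condition {\rm (i)} holds at all points of $S$, then $f$ has only
finitely many fibers up to isomorphism. Every irreducible component of
every fiber, with its reduced structure, is a spherical bundle; in
particular, it is normal with rational singularities.
\end{corollary}

\begin{proof}
The images of finitely many $U$ cover $S$, and each $S'$ has finitely
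many orbits. This gives the first assertion. A component of the fiber
at the fixed point $s'$ is $G$-stable. So it equals $G\times^IY_1$,
where $X'=G\times^IY$ and $Y_1\subseteq Y$ is closed and $I$-stable.
Now $I=G_{\aff}(I\cap G_{\ant})$, and equivariant automorphisms of a
spherical variety preserve each orbit \cite[Lem.~3.1.3]{Br07}. So $I$
preserves each component of $Y_1$. Hence $Y_1$ is irreducible, and
therefore spherical.
\end{proof}

Finally, we return to the hypothesis of global generation, now for
arbitrary singularities. The global structure theorem holds precisely
when it holds locally.

\begin{corollary}\label{cor:global}
Let a connected algebraic group $G$ act faithfully on a complete
normal variety $X$ and preserve a closed subset $D\subsetneq X$.
Assume that $\fg$ generates $\cT_X(-\log D)$.

\smallskip\noindent
{\rm (i)} $X$ is a spherical bundle $G\times^IY$ if and only if
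$(X,D)$ is locally spherical at every point.

\smallskip\noindent
{\rm (ii)} This holds if $D$ is a divisor, $\cT_X(-\log D)$ is locally
free and $(X,D)$ is log canonical. In that case, for any Levi subgroup
$L$ of $G_{\aff}$, there is a toroidal open $L$-subvariety
$Y_L\subseteq Y$ whose intersection with each $G_{\aff}$-orbit is a
single $L$-orbit.
\end{corollary}

\begin{proof}
(i) By Proposition \ref{prop:model}, $\fg$ contains a log canonical
frame if and only if such frames, tangent to $D$, exist locally. Apply
Theorem \ref{thm:orbit} and Corollary \ref{cor:sing}.

(ii) A local basis $\xi$ of $\cT_X(-\log D)$ satisfies $\Delta_\xi=D$,
so it is a log canonical frame. Let $\cE$ be the restriction to $Y$ of
the kernel of $\cT_X(-\log D)\to\cO_X\otimes\fg/\fg_{\aff}$. Write the
model of Proposition \ref{prop:model} as $G\times^I\tY$. The pull-back
of $\cE$ and the logarithmic tangent sheaf of $\tY$ are locally free
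quotients of $\cO_{\tY}\otimes\fg_{\aff}$ that agree generically, so
they are equal.

Let $Y_B$ be the open set where $\fb$ generates $\cE$, and put
$Y_L=L\cdot Y_B$. By Lemma \ref{lem:stratum}, $Y_B$ meets every closed
$G_{\aff}$-orbit, and hence every orbit. If a $B$-stable prime divisor
meets $Y_B$, then $\fg_{\aff}$ is tangent to it, so it is
$G_{\aff}$-stable. Thus $Y_L$ is toroidal. For any $G_{\aff}$-orbit
$\Omega$, the $L$-orbits in the irreducible variety $\Omega\cap Y_L$
are open, because $\fl$ generates $\cE$ there. So there is only one.
\end{proof}

Nonsingular toroidal varieties are regular, so for a normal crossings
pair, (ii) is the description given in \cite[Thm.~3.2.1]{Br07}. The
local structure of the pairs in (ii) was known from \cite{Be17}. In
(i), the sheaf $\cT_X(-\log D)$ need not be locally free.

\begin{remarks}
(i) Some condition on singularities is needed in Corollary
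\ref{cor:global}. Let $G=\PGL_2$ act on the space $\bP^3$ of binary
cubics. A basis of $\fg$ degenerates along the discriminant $D$, a
reduced quartic with a cuspidal edge. So it is a basis of
$\cT_{\bP^3}(-\log D)$. But a Borel subgroup of $G$ has dimension $2$,
and hence no open orbit.

\smallskip\noindent
(ii) Vector fields along the fibers do not suffice in Theorem
\ref{thm:main}. Near a fiber of type $I_m$, $m\ge1$, of an elliptic
surface, the relative logarithmic tangent bundle is trivial, but there
are infinitely many isomorphism classes of fibers.

\smallskip\noindent
(iii) Relative generation cannot be weakened to relative nefness. Let
$X$ be the total space of a negative line bundle on an elliptic curve,
$D$ the zero section, and $f$ the contraction of $D$. Then
$\cT_X(-\log D)$ is the pull-back of the Atiyah extension of $\cO_D$
by $\cO_D$, so it is nef on $D$. But the singularity of $S$ is not
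rational.

\smallskip\noindent
(iv) In characteristic $p>0$, take the line bundle in (iii) to be a
$p$-th power. It has a connection, so the Atiyah extension splits and
$\cT_X(-\log D)$ is trivial. Yet $S$ is not locally spherical: the
minimal resolution of a spherical surface is spherical, so its
exceptional curves are rational. Thus Theorem \ref{thm:main} fails in
every positive characteristic.
\end{remarks}

\begin{thebibliography}{BMSZ18}

\bibitem[AHR20]{AHR20}
J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for
algebraic stacks}, Ann. of Math. {\bf 191} (2020), 675--738.

\bibitem[Ar69]{Ar69}
M.~Artin, \emph{Algebraic approximation of structures over complete
local rings}, Publ. Math. IH\'ES {\bf 36} (1969), 23--58.

\bibitem[Be17]{Be17}
H.~Bergner, \emph{On the Lipman--Zariski conjecture for logarithmic
vector fields on log canonical pairs}, arXiv:1712.04052.

\bibitem[BB96]{BB96}
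F.~Bien and M.~Brion, \emph{Automorphisms and local rigidity of
regular varieties}, Compositio Math. {\bf 104} (1996), 1--26.

\bibitem[BM97]{BM97}
E.~Bierstone and P.~Milman, \emph{Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local
invariant}, Invent. Math. {\bf 128} (1997), 207--302.

\bibitem[Br07]{Br07}
M.~Brion, \emph{Log homogeneous varieties}, Proceedings of the XVIth
Latin American Algebra Colloquium, Bibl. Rev. Mat. Iberoamericana,
Madrid, 2007, 1--39; arXiv:math/0609669.

\bibitem[BSU13]{BSU13}
M.~Brion, P.~Samuel and V.~Uma, \emph{Lectures on the structure of
algebraic groups and geometric applications}, Hindustan Book Agency,
2013.

\bibitem[BMSZ18]{BMSZ18}
M.~Brown, J.~McKernan, R.~Svaldi and H.~Zong, \emph{A geometric
characterization of toric varieties}, Duke Math. J. {\bf 167} (2018),
923--968.

\bibitem[DLB22]{DLB22}
S.~Druel and F.~Lo Bianco, \emph{Numerical characterization of some
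toric fiber bundles}, Math. Z. {\bf 300} (2022); arXiv:2003.13818.

\bibitem[EGA]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III,
IV}, Publ. Math. IH\'ES, 1961--1967.

\bibitem[GKK10]{GKK10}
D.~Greb, S.~Kebekus and S.~Kov\'acs, \emph{Extension theorems for
differential forms and Bogomolov--Sommese vanishing on log canonical
varieties}, Compositio Math. {\bf 146} (2010), 193--219.

\bibitem[HM89]{HM89}
H.~Hauser and G.~M\"uller, \emph{Algebraic singularities have maximal
reductive automorphism groups}, Nagoya Math. J. {\bf 113} (1989),
181--186.

\bibitem[Ko07]{Ko07}
J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton
University Press, 2007.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge University Press, 1998.

\bibitem[MO67]{MO67}
H.~Matsumura and F.~Oort, \emph{Representability of group functors,
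and automorphisms of algebraic schemes}, Invent. Math. {\bf 4} (1967),
1--25.

\bibitem[MS21]{MS21}
J.~Moraga and R.~Svaldi, \emph{A geometric characterization of toric
singularities}, arXiv:2108.01717.

\bibitem[MFK94]{MFK94}
D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant
theory}, third edition, Springer, 1994.

\bibitem[PS08]{PS08}
C.~Peters and J.~Steenbrink, \emph{Mixed Hodge structures}, Springer,
2008.

\bibitem[Pe26]{Pe26}
G.~Pezzini, \emph{The Knop--Luna--Vust theory of spherical embeddings,
extended to non-reductive groups}, arXiv:2607.07412.

\bibitem[RG71]{RG71}
M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. {\bf 13} (1971), 1--89.

\bibitem[Ti11]{Ti11}
D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings},
Encyclopaedia Math. Sci. {\bf 138}, Springer, 2011.

\bibitem[Wi04]{Wi04}
J.~Winkelmann, \emph{On manifolds with trivial logarithmic tangent
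bundle}, Osaka J. Math. {\bf 41} (2004), 473--484.

\end{thebibliography}

\end{document}
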